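# The limit of quantum inflation in networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum inflation is the standard hierarchy of semidefinite programs for bounding the correlations of a quantum network. It is known to be complete on trees, but its limit on networks with cycles, starting with the triangle, has remained unknown. We determine this limit for every network in which two parties share at most one source: it is the set of correlations that fermionic sources can produce. For bipartite sources, we deduce that quantum inflation is complete exactly when the network is built from edges and cycles by gluing along vertices and edges. It is therefore complete for the triangle and incomplete for four pairwise connected parties. One additional family of semidefinite constraints makes it complete on all the networks considered.

## I. Introduction

A basic task in network nonlocality is to decide whether given correlations can arise from independent sources arranged in a given way [1]. For classical sources, inflation [2] solves it asymptotically: every incompatible distribution fails some test in a hierarchy of linear programs [3]. Quantum inflation [4] provides analogous tests for quantum sources. How accurately such exterior methods describe the quantum set is among the open problems of the review [1]. A hierarchy is called *complete* if it accepts all quantum correlations and rejects every other correlation at some finite level.

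Ref. [5] obtained a convergent variant of quantum inflation by bounding the operator Schmidt rank of the measurements. Because of that bound, its tests are not outer approximations of the full quantum set. The original hierarchy was proved complete for the bilocal scenario in Ref. [6], building on Ref. [7], and recently for all tree networks in Ref. [8]. In the other direction, Ref. [9] showed that fermions defeat an extension of the hierarchy to experiments in which a referee rewires the network. Its authors suggested that convergence might also fail on a fixed network, and left this open.

This article settles the question for all networks of bipartite sources. We first define the models and state the results. In Section II, we compare fermionic and ordinary sources. In Section III, we identify the limit of quantum inflation. In Section IV, we construct a complete hierarchy. Section V lists open problems.

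### A. Quantum and fermionic networks

Each party $v$ receives systems from a nonempty set $N(v)$ of sources, and has finitely many inputs and outputs. We call a network *linear* if any two parties share at most one source. Linear networks may have cycles and multipartite sources, and they include all trees. A network of bipartite sources is described by a connected simple graph, with parties as vertices and sources as edges.

A graded Hilbert space is the sum of an even and an odd subspace, with parity operator $\kappa$. Two graded spaces are exchanged by the rule $x\otimes y\mapsto(-1)^{|x||y|}y\otimes x$.

A *fermionic model* assigns to each source $s$ a graded space $V_s$ and an even unit vector $\Omega_s$. Party $v$ has POVMs $\{M^v_{a|x}\}_a$ of even operators on $\bigotimes_{s\in N(v)}V_s$. These are extended to $\bigotimes_sV_s$ using the graded exchange, and the effects of different parties must commute. With $\Omega=\bigotimes_s\Omega_s$, the correlations are

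$$
p(\bar a|\bar x)=\Omega^*\prod_vM^v_{a_v|x_v}\,\Omega .\tag{1}
$$

A *quantum model* is one in which every $V_s$ is purely even. We write $\mathcal Q\subseteq\mathcal F$ for the two sets of correlations. In both, measurements may be taken projective, by Naimark dilation with even ancillas attached to the sources.

On linear networks, $\mathcal Q$ is the set given by the commuting-operator, or "mixed", model of Refs. [6,8]. To see this, define a *slice* of an effect on $V_s$ as a matrix element taken over all its other tensor factors. By linearity, the slices of different parties generate commuting von Neumann algebras on $V_s$. By the commutation theorem $(\mathcal M\bar\otimes\mathcal N)'=\mathcal M'\bar\otimes\mathcal N'$ [10], every effect lies in the tensor product of its slice algebras.

This is the appropriate benchmark, since no computable outer hierarchy converges to the closure of the finite-dimensional correlations, even for two parties [11].

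### B. Quantum inflation

A *label* $(s,i)$, with $i\in\mathbb N$, denotes the $i$-th copy of source $s$. For each party $v$ and each choice of one copy of every source in $N(v)$, take a copy of the projective measurements of $v$. The chosen labels form its *support*. Two operators commute if they belong to different parties or have disjoint supports.

Let $\mathfrak A$ be the universal C\*-algebra of these relations, and $\mathfrak A_S$ the subalgebra generated by the operators supported in $S$. Let $\Gamma$ be the group of finite permutations of the labels that send each copy to a copy of the same source. Write $Y^i_{\bar a|\bar x}$ for the product of all parties' effects on the $i$-th copies.

We say that $p\in\mathcal I$ if $\mathfrak A$ has a $\Gamma$-invariant state $\omega$ such that, for all $n$ and all inputs and outputs,

$$
\omega\Big(\prod_{i=1}^nY^i_{\bar a_i|\bar x_i}\Big)=\prod_{i=1}^np(\bar a_i|\bar x_i).\tag{2}
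$$

Bounding the number of copies and the length of words gives the semidefinite programs of Ref. [4]. All moments are bounded by one, so a diagonal subsequence argument shows that $\mathcal I$ is exactly the set accepted at every level.

Independent copies of a fermionic model provide such a state. Indeed, even operators on disjoint factors commute, and exchanging even vectors produces no sign. Hence $\mathcal Q\subseteq\mathcal F\subseteq\mathcal I$. This state also satisfies the further identifications with marginals of $p$ that are used in practice, so including those changes none of our results.

### C. Brief overview of the results

**Theorem 1.** *On every linear network, $\mathcal I=\mathcal F$.*

A *ring graph* [12] is a graph obtained from single edges and cycles by repeatedly gluing two graphs along a vertex or along an edge, which is kept. Examples are trees, polygons, and any number of triangles with a common edge.

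**Theorem 2.** *On a network of bipartite sources, $\mathcal I=\mathcal Q$ for all numbers of inputs and outputs if and only if the network is a ring graph. In particular, quantum inflation is complete for the triangle and incomplete for $K_4$ and $K_{2,3}$.*

**Theorem 3.** *On every linear network, quantum inflation supplemented by the constraints (10) is complete for $\mathcal Q$. In particular, $\mathcal Q$ is closed.*

## II. Networks of bipartite sources

We show here that $\mathcal F=\mathcal Q$ precisely on ring graphs. Theorem 2 then follows from Theorem 1. Its incompleteness half needs only the inclusion $\mathcal F\subseteq\mathcal I$. Sets of edges are added modulo two.

### A. The triangle and other ring graphs

The idea is to move all fermionic signs into a finite auxiliary system, as in fermion-to-qubit encodings [13]. We then show that ordinary independent sources can supply that system.

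*A suitable family of cycles:* A ring graph has cycles $c_1,\dots,c_m$ that span its cycle space and such that, at each vertex $v$, the nonempty sets $c_i\cap N(v)$ are linearly independent. This is clear for an edge or a cycle. When two graphs are glued, take the union of their families. It spans, because a cycle that uses both graphs splits along the common edge. Independence persists, because an even subset of $N(v)$ contained in both graphs is empty.

*Isolating the signs:* Take a fermionic model and order the edges. Let $\Pi_q$ project onto the subspace where exactly the sources in $q$ are odd. Each effect decomposes as $M^v=\sum_zM^v_z$, where $z$ runs over the even subsets of $N(v)$ and $M^v_z\Pi_q=\Pi_{q+z}M^v_z$. For $u\ne v$, the components $M^u_z$ and $M^v_{z'}$ commute separately, because $z+z'$ determines both $z$ and $z'$.

Let $\gamma_s$ be anticommuting Hermitian unitaries, one per edge, in a faithful representation of the Clifford algebra. Their ordered products satisfy $\gamma^z\gamma^q=(-1)^{B(z,q)}\gamma^{z+q}$, where $B(z,q)$ counts the pairs $s\in z$, $t\in q$ with $t<s$. The unitary $U=\sum_q\Pi_q\otimes\gamma^q$ gives

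$$
U(M^v\otimes1)U^*=\sum_zm^v_z\otimes\gamma^z,\qquad m^v_z=\sum_q(-1)^{B(z,q)}M^v_z\Pi_q .\tag{3}
$$

Through the graded exchange, $M^v_z$ depends on the sources outside $N(v)$ only by the sign $(-1)^{B(z,q\setminus N(v))}$. This sign cancels in Eq. (3). Thus $m^v_z$ acts on the sources of $v$ alone, in the ordinary tensor product.

Since $\Omega=\Pi_\emptyset\Omega$, Eq. (1) becomes

$$
p\cdot 1=\sum_{z}\Big(\Omega^*\prod_vm^v_{z\cap N(v)}\,\Omega\Big)\prod_v\gamma^{z\cap N(v)} .\tag{4}
$$

Here $z$ runs over the cycle space, because the parity of each edge must be flipped by both of its endpoints or by neither.

Only components in $L_v=\operatorname{span}\{c_i\cap N(v)\}$ occur in Eq. (4), so we delete all the others. Deleting them amounts to averaging over conjugations by a group of products of the $\kappa_s$. It therefore preserves POVMs.

*Distributing the auxiliary system:* For $v\in c_i$, put $b_{v,i}=\gamma^{c_i\cap N(v)}$. These operators square to $-1$. The edge pairs of two different ones share at most one edge, and the operators anticommute exactly when they share one.

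Give each edge $s$ a new ordinary system carrying anticommuting Hermitian unitaries $\Lambda_{s,v,i}$, one for each endpoint $v$ and each cycle $c_i$ containing $s$. If $c_i\cap N(v)=\{s,t\}$, put

$$
g_{v,i}=\mathrm i\,\Lambda_{s,v,i}\otimes\Lambda_{t,v,i}.
$$

The $g_{v,i}$ have the same squares and commutation signs as the $b_{v,i}$. For fixed $v$, the ordered products of the $b_{v,i}$ are linearly independent. Hence $b_{v,i}\mapsto g_{v,i}$ extends to a \*-homomorphism $\theta_v$ on the span of $\{\gamma^z:z\in L_v\}$. The operators

$$
\widehat M^v=\sum_{z\in L_v}m^v_z\otimes\theta_v(\gamma^z)
$$

are the images of (3) under $\mathrm{id}\otimes\theta_v$, so they form POVMs. They commute for different parties because the commutation signs are unchanged.

On the edge $s=uv$, prepare a joint eigenvector $\phi_s$ of the commuting operators $\Lambda_{s,u,i}\Lambda_{s,v,i}$. Their eigenvalues $\pm\mathrm i$ can be chosen freely. Choose them so that, for each $i$, the product $\prod_{v\in c_i}g_{v,i}$ acts on $\phi=\bigotimes_s\phi_s$ as the scalar $\prod_{v\in c_i}b_{v,i}=\pm1$.

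Any $z$ in Eq. (4) is a sum of cycles $c_i$. Regrouping the factors cycle by cycle produces the same signs for the $g$'s as for the $b$'s. Hence $\prod_v\theta_v(\gamma^{z\cap N(v)})$ acts on $\phi$ as the scalar $\prod_v\gamma^{z\cap N(v)}$. The effects $\widehat M^v$ and the states $\Omega_s\otimes\phi_s$ therefore form a quantum model for $p$. This proves $\mathcal F=\mathcal Q$ on ring graphs.

### B. Four pairwise connected parties, and all remaining graphs

A *junction* consists of a vertex $u$, three edges $e_1,e_2,e_3$ at $u$, and three cycles $c_1,c_2,c_3$, such that:

- $c_k$ contains the two edges $e_l$ with $l\neq k$;
- no neighbour of $u$ lies on all three cycles.

The three triangles through a vertex of $K_4$ form a junction, as do the three cycles of $K_{2,3}$.

*Every graph that is not a ring graph has a junction:* We use induction on the number of vertices. Suppose that removing a vertex, or the two ends of an edge, disconnects the graph. It is then glued from two smaller connected induced subgraphs. One of them is not a ring graph, and its junction is also a junction of the whole graph.

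Otherwise the graph is 2-connected and is not a cycle. It thus contains three internally disjoint paths $R_1,R_2,R_3$ between two vertices $u$ and $w$. If $u$ and $w$ are not adjacent, the pairwise unions of these paths form a junction.

If they are adjacent, the graph stays connected after their removal. In what remains, take a shortest path joining the interiors of two of the paths, say $R_1$ and $R_2$. It closes a cycle $c_3$ through $u$ that meets $R_3$ only in $u$. Together with $c_1=R_2\cup R_3$ and $c_2=R_1\cup R_3$, this is a junction.

*The fermionic correlations:* We combine the magic square [14] with the three-leg signature of Fermi statistics of Ref. [15]. Each source sends one Majorana operator to each endpoint, in an even eigenstate of their product, as in Ref. [16]. If every party on a cycle measures the Hermitian product of its two Majorana operators on that cycle, the outcomes multiply to a fixed sign. With suitable signs, the observables $\sigma_1,\sigma_2,\sigma_3$ of $u$ for the cycles $c_1,c_2,c_3$ obey the Pauli algebra.

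Choose a neighbour $t$ of $u$, and number the cycles so that $t\notin c_1$. The source $ut$ also emits an ordinary singlet, with Pauli observables $\tau_l$ at either end. Party $u$ receives a row or column of the square

$$
\begin{matrix}\sigma_1&\tau_1&\sigma_1\tau_1\\ \tau_2&\sigma_2&\sigma_2\tau_2\\ \sigma_1\tau_2&\sigma_2\tau_1&\sigma_3\tau_3\end{matrix}\tag{5}
$$

and measures its three entries. Their product is $-1$ for the last column and $+1$ otherwise.

Every other party receives a cell of the square and outputs a sign. It measures its Majorana observable for $c_k$ if it lies on $c_k$ and the cell contains $\sigma_k$. Party $t$ also measures $\tau_l$ if the cell contains it, and multiplies its outcomes. A party with nothing to measure is *idle* and outputs $+1$.

This defines $p\in\mathcal F$. When all other parties receive the same cell, their outputs determine the value that $u$ assigns to it. Suppose that $p$ had a projective quantum model.

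*Perfect correlations force product vectors:* Fix a cell, and let $A$ be the observable of $u$ for it in either context. Fix an edge $s=uv$, and let $C$ be the observable of $v$. Then $ACR\,\Omega=\Omega$, where $R$ is, up to sign, the product of the remaining parties' observables. The operators $A,C,R$ are commuting Hermitian unitaries, and $R$ does not act on $V_s$. Let $Y$ and $Z$ denote the other sources of $u$ and of $v$, which are disjoint.

Since $A\Omega=RC\Omega$, the vectors $A\Omega$ and $C\Omega$ have the same reduced state on $V_s$. Let $x$ be a unit vector in its support. The vector $AC\Omega=CA\Omega=R\Omega$ has $\Omega_s$ as a tensor factor. Inserting the Schmidt decompositions of $C\Omega$ and of $A\Omega$ gives

$$
A(x\otimes\Omega_Y)=\Omega_s\otimes y,\qquad C(x\otimes\Omega_Z)=\Omega_s\otimes z
$$

for some unit vectors $y,z$. Applying $AC=CA$ to $x\otimes\Omega_Y\otimes\Omega_Z$ yields

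$$
A(\Omega_s\otimes\Omega_Y)\otimes z=C(\Omega_s\otimes\Omega_Z)\otimes y ,
$$

with the factors in their proper places. So $A(\Omega_s\otimes\Omega_Y)$ is a product across $s|Y$. As $s$ was arbitrary, it equals $\bigotimes_{s\in N(u)}x_s$ for some unit vectors $x_s$.

*The observables factorise:* Let $\mathcal N_s$ be the unital \*-algebra generated by the slices on $V_s$ of all observables of $v$. It commutes with the observables of $u$. Put $K_s=\overline{\mathcal N_s\Omega_s}$ and $K=\bigotimes_{s\in N(u)}K_s$.

The projector onto $K_s$ commutes with $C$ and $R$, so $x_s\in K_s$. Moreover, $A\bigotimes_s n_s\Omega_s=\bigotimes_s n_sx_s$ for all $n_s\in\mathcal N_s$. Hence

$$
A|_K=\bigotimes_{s\in N(u)}A_s
$$

with isometries $A_s$ of $K_s$, which are unitary because $A^2=1$. This restriction is determined by $A\Omega$, so it does not depend on the context. If $v$ is idle, then $A\Omega=R\Omega$, and $A_s$ is a scalar.

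*The contradiction:* Let $S_1,S_2,T_1,T_2,G$ be the restrictions to $K$ for the cells $\sigma_1,\sigma_2,\tau_1,\tau_2,\sigma_3\tau_3$. By the first two rows and columns of (5), each $S_k$ commutes with each $T_l$. The last row and column give

$$
G=S_1S_2\,T_2T_1=-S_1S_2\,T_1T_2 .\tag{6}
$$

So $T_1$ and $T_2$ anticommute. Since $S_1T_1$ commutes with $S_2T_2$, the operators $S_1$ and $S_2$ anticommute too.

Now consider any edge $s=uv$. If $v\notin c_1$ or $v\notin c_2$, then $(S_1)_s$ or $(S_2)_s$ is a scalar. Otherwise $v\ne t$ and $v\notin c_3$. In that case $(T_1)_s$, $(T_2)_s$ and $G_s$ are scalars, and by Eq. (6) so is $(S_1)_s(S_2)_s$.

In every case $(S_1)_s$ and $(S_2)_s$ commute. Therefore $S_1$ and $S_2$ commute, which is a contradiction. We conclude that $p\in\mathcal F\setminus\mathcal Q$.

## III. The limit of inflation in general networks

We now prove that $\mathcal I\subseteq\mathcal F$ on linear networks. The difficulty is that an inflation state supplies measurements but no Hilbert spaces for the sources. We first realise the sources as objects of a tensor category. We then discard a part of each object that does not affect $p$. The Doplicher–Roberts theorem turns what remains into graded Hilbert spaces.

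### A. Making the copies independent

This step is a de Finetti argument in the manner of Refs. [3,5,17]. Let $\omega$ be an extreme point of the set of invariant states, and let $0\le b\le1$ have finite support. For finitely supported $a$, put $\omega_b(a)=\omega(a\,\pi(b))$, where $\pi\in\Gamma$ moves the support of $b$ away from that of $a$. By invariance, the choice of $\pi$ is irrelevant.

The functionals $\omega_b$ and $\omega_{1-b}$ are positive and invariant, and they sum to $\omega$. Extremality gives $\omega_b=\omega(b)\omega$. By linearity,

$$
\omega(ab)=\omega(a)\omega(b)\quad\text{whenever $a$ and $b$ have disjoint supports.}\tag{7}
$$

Given $p\in\mathcal I$, consider the continuous affine function

$$
\Delta(\omega)=\sum_{\bar a,\bar x}\omega\Big(\big(Y^1_{\bar a|\bar x}-p(\bar a|\bar x)\big)\big(Y^2_{\bar a|\bar x}-p(\bar a|\bar x)\big)\Big).
$$

It vanishes at a state obeying Eq. (2). Its minimum over the invariant states is attained at an extreme point, where it is a sum of squares by Eq. (7). We may therefore fix an invariant state $\omega$ that obeys Eq. (7) and $\omega(Y^1_{\bar a|\bar x})=p(\bar a|\bar x)$.

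### B. From a state to a tensor category

Let $(H,\psi)$ be the GNS representation of $\omega$, with $\Gamma$ acting by unitaries $U_\pi$. For a finite set $S$ of labels, let $H_S$ be the space of vectors fixed by all permutations that fix $S$ pointwise, and let $E_S$ project onto it. Then

$$
E_SE_T=E_{S\cap T},\qquad H_\emptyset=\mathbb C\psi .\tag{8}
$$

The first identity is familiar from the representation theory of the infinite symmetric group [18]. To prove it, take $\xi\in H_T$ and permutations $\pi_n$ that fix $S$ pointwise and send $T\setminus S$ to infinity. Any weak limit point $\xi'$ of $U_{\pi_n}\xi$ lies in $H_{S\cap T}$, and $E_S\xi=E_S\xi'=\xi'$. For $S=\emptyset$ and $\xi=a\psi$, Eq. (7) gives $\xi'=\omega(a)\psi$. This proves the second identity.

A source-preserving bijection $S\to S'$ induces a unitary $H_S\to H_{S'}$, independent of its extension to an element of $\Gamma$. We may thus speak of $H_S$ for any finite set whose elements are marked by sources. These sets are our objects, with tensor product $\sqcup$ and unit $\mathbf 1=\emptyset$.

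A morphism $S\to T$ will be a uniformly bounded family of operators $f_W:H_{S\sqcup W}\to H_{T\sqcup W}$, indexed by finite marked sets $W$ and compatible with their relabellings. The *elementary* families are:

1. relabellings $S\to T$;
2. the action of an element $a\in\mathfrak A_S$, with $T=S$;
3. the inclusions $H_{S\sqcup W}\subseteq H_{T\sqcup W}$ for $S\subseteq T$, and their adjoints.

Define $\operatorname{Hom}(S,T)$ as the ultraweakly closed span of the composites of elementary families. Put $(f\otimes1_{S'})_W=f_{S'\sqcup W}$, and define $1_{S'}\otimes f$ by relabelling.

Morphisms acting on different tensor factors commute. By separate ultraweak continuity of composition, it suffices to check this for elementary families. For relabellings it holds by construction. Algebra elements with disjoint supports commute, and $a\in\mathfrak A_S$ commutes with $E_{S'}$ whenever $S'\supseteq S$. Two inclusions commute, as do their adjoints. An inclusion commutes with the adjoint of another by Eq. (8).

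We obtain a symmetric tensor category with adjoints, in which each $\operatorname{End}(X)$ is a von Neumann algebra and $f\mapsto f\otimes1$ is normal. Adjoin finite direct sums, and a subobject $(X,e)$ for each projection $e\in\operatorname{End}(X)$. The resulting category $\mathcal C$ has two further properties.

- **(C1)** $\operatorname{End}(\mathbf 1)=\mathbb C$.
- **(C2)** A morphism $f:X\to Y$ vanishes if $(f\otimes1_W)\xi=0$ for all $W$ and all $\xi:\mathbf 1\to X\otimes W$.

For (C1), an element of $\operatorname{End}(\mathbf 1)$ commutes with inclusions, so it defines a bounded operator on $H$. This operator commutes with $\mathfrak A$ and preserves $\mathbb C\psi$, so it is a scalar. For (C2), it suffices to treat the original objects. There the hypothesis gives $f_W\,a\psi=0$ for all $W$ and all $a\in\mathfrak A_{X\sqcup W}$. The $f_W$ are compatible and uniformly bounded, and such vectors are dense.

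A *model in $\mathcal C$* consists of objects $X_s$, isometries $\Omega_s:\mathbf 1\to X_s$, and POVMs in $\operatorname{End}(\bigotimes_{s\in N(v)}X_s)$ that commute for different parties. By (C1), Eq. (1) defines its correlations. Our $p$ has such a model: let $X_s$ be one copy of $s$, let $\Omega_s$ be the inclusion, and use the generators of $\mathfrak A$.

### C. Finite and discrete objects

Call an object $D$ *finite* if it has a dual. This means that there are an object $\bar D$ and morphisms $\mathrm{ev}:D\otimes\bar D\to\mathbf 1$ and $\mathrm{coev}:\mathbf 1\to\bar D\otimes D$ with

$$
(\mathrm{ev}\otimes1)(1\otimes\mathrm{coev})=1_D,\qquad(1\otimes\mathrm{ev})(\mathrm{coev}\otimes1)=1_{\bar D}.
$$

The first identity alone implies finiteness. It makes the second composite an idempotent, and one replaces $\bar D$ by the range of that idempotent. Finite objects are closed under sums, tensor products and subobjects. A finite tensor factor can be *bent*, that is, moved from the output of a morphism to its input as its dual.

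Call a projection $e$ finite if $(X,e)$ is finite. By polar decomposition, a morphism with finite domain has a finite range projection. In particular, the join of two finite projections is finite, so the finite projections on $X$ increase to a supremum $P_X$.

Call $X$ *discrete* if $P_X=1$, and call $(X,P_X)$ the discrete part of $X$. Write $P_X^\perp=1-P_X$.

**Lemma 1.** *Let $T$ be discrete.*

1. *For every $f:X\to Y$, we have $fP_X=P_Yf$.*
2. *$P_{X\otimes T}=P_X\otimes1_T$.*
3. *For $\eta:\mathbf 1\to X\otimes Z$ and $f:Y\otimes X\to T$, the morphism $h=(f\otimes1_Z)(1_Y\otimes\eta)$ satisfies $hP_Y^\perp=0$.*

*Proof.* (1) If $e$ is finite, then $fe$ has finite range. Thus $fP_X=P_YfP_X$. Apply the same to $f^*$.

(2) Tensor products of finite projections are finite, which gives $P_{X\otimes T}\ge P_X\otimes1$. Conversely, take $t:D\to X\otimes T$ with $D$ finite, and a finite projection $e$ on $T$. Bending $(T,e)$ turns $(1\otimes e)t$ into a morphism from a finite object to $X$. Hence $(P_X^\perp\otimes e)t=0$. Now let $e$ increase to $1$.

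(3) First let $T=\mathbf 1$. Let $e$ be the spectral projection of $hh^*$ for $[\epsilon,\infty)$, with $\epsilon>0$, and put $g=h^*(hh^*)^{-1}e$. Then $hg=e$. The morphisms $\mathrm{ev}=f(g\otimes1_X)$ and $\mathrm{coev}=(1_X\otimes e)\eta$ satisfy the first duality identity for $(Z,e)$. So $e$ is finite, and letting $\epsilon\to0$ gives $P_Z^\perp h=0$.

For general $T$, bend a finite subobject $(T,e')$ and apply the previous case to obtain $(e'\otimes P_Z^\perp)h=0$. Let $e'$ increase to $1$, and use (2) and (1). ∎

We use the following form of the Doplicher–Roberts theorem [19,20]:

> A symmetric tensor C\*-category with duals, direct sums, subobjects and $\operatorname{End}(\mathbf 1)=\mathbb C$ is equivalent, as a symmetric tensor \*-category, to the category of finite-dimensional unitary representations of a compact group, graded by a central element of square one and equipped with the graded exchange.

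It gives a faithful symmetric tensor \*-functor $\Phi$ from the finite objects to graded Hilbert spaces and even maps. Each finite object is a finite sum of irreducible ones, and the image of an irreducible object is purely even or purely odd.

This functor extends to discrete objects. Let $\Phi(X)$ be the Hilbert space inductive limit of the spaces $\Phi(X,e)$ over finite $e$. Morphisms send finite subobjects into finite subobjects, so they act on these limits, compatibly with composition and adjoints.

The natural isometry $\Phi(X)\otimes\Phi(Y)\to\Phi(X\otimes Y)$ is onto. Indeed, for a finite projection $g$ on $X\otimes Y$, the net $g(e\otimes e')g$ increases to $g$ in a finite-dimensional algebra, and so converges in norm. Consequently, **a model in $\mathcal C$ whose sources are all discrete gives a fermionic model with the same correlations.**

### D. Discarding the rest of a source

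Take a model in $\mathcal C$ and one of its sources $X$. Put $P=P_X$ and $X_0=(X,P)$. By Lemma 1, $P\Omega_X=\Omega_X$. Replace $X$ by $X_0$, and each effect $M$ acting on $X$ by $PMP$. The new effects form POVMs, and they commute with the effects of parties not attached to $X$. Two things remain to be checked.

*The parties attached to $X$ still commute:* Let $A\in\operatorname{End}(X\otimes Y)$ and $C\in\operatorname{End}(X\otimes Z)$ be effects of two such parties. By linearity of the network, $Y$ and $Z$ are distinct tensor factors. Let $A_0,C_0$ be the compressed effects.

Fix an object $W$, and let $T$ be the discrete part of $Y\otimes Z\otimes W$. By Lemma 1, $A_0$ and $C_0$ restrict to endomorphisms $A',C'$ of $X_0\otimes T$. Every morphism $\mathbf 1\to X_0\otimes Y\otimes Z\otimes W$ has range in this subobject. By (C2), it therefore suffices to show that $A'$ and $C'$ commute. We have two related commutation relations.

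- On $X_0\otimes X_0\otimes T$, the morphisms $A'_{13}$ and $C'_{23}$ commute. They are restrictions of $A_0$ and $C_0$ acting on disjoint tensor factors.
- On $X_0\otimes T\otimes T$, the morphisms $A'_{12}$ and $C'_{13}$ commute. To see this, let the original $A$ and $C$ share $X$ but use separate copies of $Y\otimes Z\otimes W$. They commute, and still do after each copy is compressed to $T$. By Lemma 1 they then commute with $P$, so they restrict to $X_0$.

Applying $\Phi$ and Lemma 2 of the Appendix gives $A'C'=C'A'$.

*The correlations are unchanged:* Let $M_1,\dots,M_r$ be effects of the parties attached to $X$, and let $R$ be the product of the effects of all other parties. Then $R$ commutes with each $M_k$ and with $\operatorname{End}(X)$. The difference between the old and the new probability is the sum, over $k=1,\dots,r-1$, of

$$
t=\Omega^*R\,L\,C\,P^\perp A\,\Omega,\tag{9}
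$$

where $L=PM_1P\cdots M_{k-1}P$, $C=M_k$ and $A=M_{k+1}\cdots M_r$.

Let $Y$ and $Z$ denote the other sources on which $A$ and $C$ act, respectively. By linearity they are disjoint, and $L$ acts on neither. Define

$$
\alpha=(1_X\otimes\Omega_Y^*)\,A\,(\Omega_X\otimes1_Y):Y\to X,\qquad
\beta=P\,C\,(1_X\otimes\Omega_Z):X\to X_0\otimes Z .
$$

Since $A$ and $C$ commute, we have, suppressing identities and exchanges,

$$
\beta\alpha=P\,\Omega_Y^*\,CA\,\Omega_X\Omega_Z=(P\,\Omega_Y^*A)\,(C\,\Omega_X\Omega_Z).
$$

This has the form of $h$ in Lemma 1, with $f=P\,\Omega_Y^*A$ and $\eta=C\,\Omega_X\Omega_Z$. Hence

$$
\beta P^\perp\alpha=\beta\alpha P_Y^\perp=0 .
$$

Let $\Pi\in\operatorname{End}(X)$ be the support projection of $\beta P^\perp$. Then $\beta P^\perp=\beta\Pi$ and $\Pi\alpha=0$.

In Eq. (9), the isometry $\Omega_Z$ passes through $P^\perp A$, and $L$ ends with $P$. So the expression contains the factor $\beta P^\perp$, and we may replace $P^\perp$ by $\Pi$. We then move $R$ to the right:

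$$
t=\Omega^*L\,C\,\Pi\,A\,R\,\Omega .
$$

Now $\Omega_Y^*$ passes through $LC\Pi$, and $\Omega_X$ passes through $R$. The expression thus contains the factor $\Pi\alpha$, and $t=0$.

Applying this replacement to each source in turn gives a model for $p$ with discrete sources. Hence $p\in\mathcal F$. This proves Theorem 1, and with it Theorem 2.

## IV. A complete hierarchy

By Theorem 1, the only information that quantum inflation misses is an exchange sign. That sign can be tested. Take two copies of a bipartite pure state and exchange their first halves. For ordinary systems, the overlap with the initial state is the purity of a reduced state, which is positive. If the exchanged system is odd, the overlap is negative.

Let $\ell,\ell'$ be two copies of one source. Let $T,T'$ be finite sets of labels with a source-preserving bijection between them, and let $J$ be a further finite set, all these labels being distinct. For $a$ supported in $\{\ell\}\cup T$, write $a[\ell',T]$, $a[\ell,T']$ and so on for its relabelled versions.

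We impose positivity of the matrix indexed by triples $(a,b,d)$ of words, where $a,b$ are supported in $\{\ell\}\cup T$ and $d$ is supported in $J$:

$$
\Big[\,\omega\big(d^*d'\;b[\ell,T']^*\,a'[\ell',T]^*\,a[\ell,T]\,b'[\ell',T']\big)\Big]_{(a,b,d),(a',b',d')}\succeq0 .\tag{10}
$$

Each level of the hierarchy includes the principal submatrices whose entries are among its moments. The levels remain nested semidefinite programs, with no new variables. Condition (10) resembles the reflection positivity that characterises edge-colouring models in Ref. [21].

*Quantum models satisfy the constraints:* In independent copies of a quantum model, view the vector $a\Omega$ as a Hilbert–Schmidt matrix $\hat a$, with rows for $\ell$ and columns for $T$. The entry in (10) equals

$$
\langle d\Omega,d'\Omega\rangle\,\operatorname{Tr}\big[(\hat a^*\hat b)^*(\hat a'^*\hat b')\big].
$$

So the matrix is a Gram matrix.

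*The constraints exclude odd systems:* Suppose that $p$ passes every level. As before, a limit state satisfies Eqs. (2) and (10). For a polynomial $a=\sum_i\lambda_ia_i$, evaluate the quadratic form (10) on the coefficients $\bar\lambda_i\lambda_j\mu_k$, with arbitrary $\mu_k$. By continuity, this gives

$$
\omega\big(y\;a[\ell,T']^*\,a[\ell',T]^*\,a[\ell,T]\,a[\ell',T']\big)\ge0\tag{11}
$$

for all $a\in\mathfrak A_{\{\ell\}\cup T}$ and all positive $y\in\mathfrak A_J$.

The invariant states obeying (11) form a compact convex set. Because of the factor $y$, the functionals $\omega_b$ of Section III A inherit (11). We may therefore run that argument within this set, and build $\mathcal C$ from a state obeying both (7) and (11).

For $\xi:\mathbf 1\to\{\ell\}\sqcup T$, put $\varpi(\xi)=(\xi\otimes\xi)^*\Sigma\,(\xi\otimes\xi)$, where $\Sigma$ exchanges the two copies of $\ell$. If $\xi=a\Omega$, then $\varpi(\xi)\ge0$ by (11) with $y=1$.

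For general $\xi$, tensoring with $\Omega_W$ enlarges $T$ and leaves $\varpi$ unchanged. By (C1), the norm of a morphism out of $\mathbf 1$ equals the norm of its value on $\psi$. So, for large $W$, the morphism $\xi\otimes\Omega_W$ is arbitrarily close to one of the form $a\Omega$. Hence $\varpi(\xi)\ge0$ always.

Suppose that a source of the reconstructed fermionic model had a nonzero odd subspace. Then $\{\ell\}$, for $\ell$ a copy of that source, would contain an irreducible finite subobject $D$ with $\Phi(D)$ odd. Its dual is irreducible, so it embeds in one of the original objects $T$. Duality gives a nonzero morphism

$$
\xi:\mathbf 1\to D\otimes\bar D\subseteq\{\ell\}\sqcup T .
$$

Both factors are odd, so computing with $\Phi$ gives $\varpi(\xi)=-\sum_j\nu_j^4<0$, where the $\nu_j$ are the Schmidt coefficients of $\Phi(\xi)$. This is a contradiction. All sources are therefore even, and $p\in\mathcal Q$.

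Each level accepts a closed set of correlations, since its moments are bounded and its constraints are continuous in $p$. So $\mathcal Q$ is closed, and Theorem 3 is proved.

## V. Conclusions and open problems

On linear networks, quantum inflation characterises fermionic correlations. On the triangle, and on every other ring graph, these coincide with the quantum correlations, so every incompatible distribution is rejected at a finite level.

On every other graph, the explicit correlations of Section II B pass all levels without being quantum. Since $\mathcal Q$ is closed, they lie at a positive distance from it. The advantage of fermions found in Ref. [9] thus also occurs in a fixed network, where it survives a small amount of noise. Constraints (10) remove this gap.

**Parties that share several sources.—** Section III D uses linearity. The limit of quantum inflation remains open when two parties share several multipartite sources, as with four parties and a source for each triple.

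**Quantitative bounds.—** Our proofs give no estimate of the level needed to reject a given distribution, and no explicit noise tolerance for the fermionic correlations.

**Networks without inputs.—** Theorems 1 and 3 cover this case, but our separation uses inputs. Can fermions outperform ordinary sources on $K_4$ when each party performs a single measurement?

## Appendix: A commutation lemma

**Lemma 2.** *Let $A,C$ be even self-adjoint bounded operators on a product $V\otimes K$ of graded Hilbert spaces. Suppose that $A_{12}$ commutes with $C_{13}$ on $V\otimes K\otimes K$, and that $A_{13}$ commutes with $C_{23}$ on $V\otimes V\otimes K$, where operators are placed using the graded exchange. Then $AC=CA$.*

*Proof.* Write $A=A^0+A^1$, where $A^0$ commutes with both parity operators and $A^1$ anticommutes with both. Do the same for $C$. Let square brackets denote placement in the ordinary tensor product, so that $C_{13}=C^0_{[13]}+C^1_{[13]}\kappa_2$.

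Conjugation by $\kappa_2$ and $\kappa_3$ separates the four terms of the first commutator, and gives

$$
A^i_{[12]}C^j_{[13]}=(-1)^{ij}\,C^j_{[13]}A^i_{[12]} .
$$

Hence homogeneous slices $n$ of $A$ and $n'$ of $C$ on $V$ satisfy $nn'=(-1)^{|n||n'|}n'n$. The same relation then holds for homogeneous elements of the graded von Neumann algebras $\mathcal N_A,\mathcal N_C$ that these slices generate. The second hypothesis gives the same relation for the slice algebras $\mathcal M_A,\mathcal M_C$ on $K$.

By the commutation theorem [10], $A\in\mathcal N_A\bar\otimes\mathcal M_A$. Being even, $A$ is a weak limit of sums of operators $n\otimes m$ with $|n|=|m|$. Likewise, $C$ is a weak limit of sums of operators $n'\otimes m'$ with $|n'|=|m'|$. Each $n\otimes m$ commutes with each $n'\otimes m'$, because the two signs cancel. Taking the two limits in turn gives $AC=CA$. ∎
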